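\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{fullpage,amsmath,amssymb,amsthm,enumerate,algorithm}
\usepackage[noend]{algpseudocode}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\epsilon}
\newcommand{\tO}{\tilde O}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cC}{\mathcal C}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\gap}{gap}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\KL}{KL}

\title{Decomposing into Expanders, Massively and Quickly}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show how to compute an expander decomposition of a weighted graph in
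$o(\log n)$ rounds of Massively Parallel Computation (MPC), with strongly
sublinear space per machine and almost linear total space. To our knowledge,
all earlier algorithms need a polylogarithmic number of rounds in this regime.

The algorithm clusters vertices by correlated sampling from their personalized
PageRank distributions. Doing so requires finding walks of polynomially small
probability from all vertices at once. We find them by adapting the
bootstrapping technique of Łącki, Mitrović, Onak, and Sankowski, in which
samples from one Markov chain are used to build a sampler for a nearby one. An
entropy argument shows that $O(\log\log n)$ clustering steps can replace the
usual recursion of logarithmic depth.

When a fraction $\eps\ge 1/\poly\log n$ of the edge weight may be cut, we obtain:
\begin{itemize}
\item conductance $1/\poly\log n$ in $O(\log^c n)$ rounds, for every constant $c>0$;
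\item conductance $2^{-O(\log^2\log n)}$ in $O(\log^4\log n)$ rounds.
\end{itemize}
Both algorithms use $\tO(m)+n^{1+o(1)}$ total space. Under the
\textsc{1-vs.-2-Cycles} conjecture, $\Omega(\log\log n)$ rounds are necessary for
$\eps=1/\log n$.
\end{abstract}

\section{Introduction}

After deleting an $\eps$ fraction of its edges, every graph can be made to fall
apart into pieces of conductance $\Omega(\eps/\log n)$~\cite{GR99,KVV04}. Such
\emph{expander decompositions} are among the most widely used tools in graph
algorithms. They underlie fast Laplacian solvers and sparsifiers~\cite{ST04},
dynamic spanning forests~\cite{NS17,Wul17}, distributed triangle
listing~\cite{CS19}, and maximum flow in almost linear time~\cite{CKL22}.

We study the problem in the MPC model with $n^{\gamma}$ words per machine, for a
constant $\gamma<1$. Simulating a PRAM algorithm gives polylogarithmically many
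rounds, and the central question about this regime is which problems admit
$o(\log n)$ rounds. For expanders, two related tasks are known to do so. One can
find the connected components of a graph when they are \emph{promised} to be
expanders~\cite{ASW19}, and one can \emph{test} whether a bounded-degree graph is an
expander or far from one~\cite{LMOS20}. This leaves open whether one can
\emph{find} the expanders in an arbitrary graph in $o(\log n)$ rounds. We show
that one can.

There are three obstacles. First, decomposition algorithms are recursive:
cutting edges creates new sparse cuts, and the standard analysis only shows
that cluster sizes drop by a constant factor per level. Second, a single level
relies on an iterative routine, such as a diffusion or a cut-matching game,
with at least logarithmically many steps. Third, the resulting clusters are
only close to expanders, and trimming them is again iterative.

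Our starting point is the PageRank algorithm of Łącki, Mitrović, Onak, and
Sankowski~\cite{LMOS20}. They face a circular problem: sampling walks quickly
requires the stationary distribution, which is what the walks are meant to
estimate. They resolve it by moving through a short sequence of chains, and
reinterpreting the walks of each chain to obtain the estimate for the next.
We use this idea to resolve a similar circularity in sampling \emph{rare} walks.
That gives a fast clustering step and removes the second obstacle. We then show
that very few such steps are needed, and that one PageRank vector suffices for
trimming.

\subsection{Our Results}

Let $G=(V,E,w)$ be an undirected graph with $n$ vertices, $m$ edges, and
arbitrary positive weights. The volume $\vol(S)$ is the sum of the weighted
degrees in $G$ of the vertices of $S$.

\begin{definition}
A set $U\subseteq V$ is \emph{$\phi$-expanding} if
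$w(S,U\setminus S)\ge\phi\cdot\min\{\vol(S),\vol(U\setminus S)\}$ for all
$S\subseteq U$. An \emph{$(\eps,\phi)$-expander decomposition} is a partition of $V$
into $\phi$-expanding sets such that the edges between different sets have total
weight at most $\eps\, w(E)$.
\end{definition}

This is the strong form of the definition: only edges inside $U$ count towards
its expansion, while volumes are measured in all of $G$. Our main result is the
following tradeoff.

\begin{theorem}\label{thm:main}
Let $L=\log n$, $\eps\in[n^{-1/3},1/2]$, and $\delta\in[1/L,1]$, and let
$1\le k\le\lceil\log L\rceil$ be an integer. There is an MPC algorithm with
strongly sublinear space per machine that, with probability at least $1-1/n$,
computes an $(\eps,\phi)$-expander decomposition with $\phi=\eps^2/L^{O(k)}$. It takes
\[
O\!\left(\frac{kL^{1/k}}{\delta}\left(1+\frac{\log(1/\eps)}{\log L}\right)
\bigl(k\log L+\log(1/\eps)\bigr)\right)
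\]
rounds and $\tO(m)+n^{1+\delta}(L^k/\eps)^{O(1)}$ total space.
\end{theorem}

Taking $\delta=1/\log L$, and $k$ either constant or $\lceil\log L\rceil$, gives the two
ends of the tradeoff.

\begin{corollary}\label{cor:main}
Let $\eps\ge1/\poly\log n$. With $\tO(m)+n^{1+o(1)}$ total space, one can compute an
$(\eps,\phi)$-expander decomposition
\begin{enumerate}[(i)]
\item with $\phi=1/\poly\log n$ in $O(\log^c n)$ rounds, for every constant $c>0$;
\item with $\phi=2^{-O(\log^2\log n)}$ in $O(\log^4\log n)$ rounds.
\end{enumerate}
\end{corollary}

For constant $\delta$, the round complexity in (ii) becomes $O(\log^3\log n)$. At
$\eps=1/\log n$, these bounds are within a polynomial of the following conditional
lower bound.

\begin{theorem}\label{thm:lower}
Let $\eps\in[1/n,1/2]$ and $\phi>0$. Under the \textsc{1-vs.-2-Cycles} conjecture,
computing an $(\eps,\phi)$-expander decomposition with probability $1-1/n$, using
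strongly sublinear space per machine and polynomial total space, takes
$\Omega(\log(1/\eps))$ rounds.
\end{theorem}

\paragraph{PRAM and balanced cuts.}
In the setting of Corollary~\ref{cor:main}(ii), our algorithm has almost linear
work and depth $\log n\cdot\poly(\log\log n)$ on a PRAM. Theorem~\ref{thm:main} also
gives a Cheeger-type approximation for balanced cuts. See
Sections~\ref{sec:pram} and~\ref{sec:balanced}.

\paragraph{What we do not achieve.}
We do not obtain conductance $1/\poly\log n$ and $\poly(\log\log n)$ rounds at the
same time. Our conductance is quadratic in $\eps$, while the slower flow-based
algorithms achieve a linear dependence. We have not optimized any exponents.

\subsection{Previous Research}

\paragraph{Sequential algorithms.}
Spielman and Teng~\cite{ST04} computed a weak form of expander decomposition in
nearly linear time. Nanongkai and Saranurak~\cite{NS17} and
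Wulff-Nilsen~\cite{Wul17} obtained the strong form by controlling the recursion
with a decreasing sequence of conductance parameters. Saranurak and
Wang~\cite{SW19} introduced flow-based trimming and achieved
$\phi=\Omega(\eps/\log^3n)$ in $\tO(m/\phi)$ time. Our schedule of parameters resembles
those of~\cite{NS17,Wul17}. Their measure of progress is volume, which is
polynomial in $n$. Ours is entropy, which is at most $\ln n$.

\paragraph{Parallel and distributed algorithms.}
Chang and Saranurak~\cite{CS19,CS20} gave CONGEST algorithms, including one with
$\poly(\log n/\eps)$ rounds. The closest result to ours is due to Chen,
Meierhans, Probst Gutenberg, and Saranurak~\cite{CMPS25}, who achieve
$\phi=\eps/\poly\log n$ with $m\poly(\log n/\eps)$ work and $\poly(\log n/\eps)$ depth.
Its simulation in MPC takes $\poly(\log n/\eps)$ rounds. A machine with nearly
linear space can instead hold a suitable sparsifier of the whole
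graph~\cite{FKM23}, but this is impossible in our regime.

\paragraph{Random walks in MPC.}
Bahmani, Chakrabarti, and Xin~\cite{BCX11} generate walks of length $l$ in
$O(\log l)$ rounds by doubling. Their walks are correlated across starting
vertices, which is harmless for us. Independent walks are generated
in~\cite{ASW19} for regular graphs and in~\cite{LMOS20} for general graphs.

\paragraph{Other ideas that we use.}
Importance sampling with an estimated Doob transform is classical; see,
e.g.,~\cite{KBCP99}. So is correlated sampling~\cite{KT02}. We use its version with
exponential clocks, which appears in information theory~\cite{LE18} and is
related to the clustering of~\cite{MPX13}. Entropy bounds on the distance between
walk distributions of adjacent vertices appear in~\cite{BDKY15}, and such
distances are related to isoperimetry in~\cite{HL24}. Information as a potential
is familiar from regularity lemmas~\cite{Tao06} and correlation
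rounding~\cite{RT12}. Level sets of PageRank vectors are used to find cuts
in~\cite{ACL06}.

\section{Preliminaries}

We write $\log$ for the binary logarithm and $L=\log n$, and we assume that $n$
exceeds a sufficiently large constant. The input has no self-loops. Isolated
vertices are output as singletons and then ignored.

Intermediate graphs have at most $n$ vertices and may have self-loops, each of
which contributes its weight once to the degree. The random walk on such a
graph has transition matrix $P(u,v)=w(u,v)/\deg(u)$, which is reversible with
respect to $\pi(u)=\deg(u)/\vol(V)$. A \emph{stationary walk} $X_0,X_1,\dots$ has
$X_0\sim\pi$. Writing $\langle f,g\rangle=\sum_u\pi(u)f(u)g(u)$, reversibility gives
\begin{equation}\label{eq:dirichlet}
\E\bigl[(f(X_s)-f(X_0))(g(X_s)-g(X_0))\bigr]=2\langle (I-P^s)f,g\rangle .
\end{equation}

For a partition $\cC$ of $V$, the graph $G_\cC$ is obtained by replacing every edge
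between different clusters with a self-loop of the same weight at each
endpoint. This preserves degrees, and hence $\pi$. We write $C(u)$ for the cluster
of $u$, and $\pi_C$ for $\pi$ conditioned on $C$. Finally, $G\{U\}$ is the restriction
of $G_{\{U,V\setminus U\}}$ to $U$.

\subsection{The MPC Model}

In the MPC model~\cite{KSV10,GSZ11}, the input is spread over machines with
$O(n^\gamma)$ words each, for an arbitrary constant $\gamma\in(0,1)$. In one round, a
machine computes locally and then sends and receives $O(n^\gamma)$ words. Sorting
and segmented prefix sums on polynomially many records take $O(1)$ rounds and
linear total space~\cite{GSZ11}. Consequently, so do aggregating values by key
and answering a batch of table lookups. We use no other primitives.

We describe the algorithms with real numbers. Floating-point numbers with
$O(\log n)$-bit mantissas suffice, because all our error tolerances are at least
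inverse polynomial.

\subsection{Personalized PageRank}

For $\lambda\in(0,1/2]$, a \emph{$\lambda$-walk} is a random walk that, before each step,
stops with probability $\lambda$. Its length $\tau$ satisfies $\E\tau\le1/\lambda$ and
$\PP[\tau\ge t]\le e^{-\lambda t}$. The endpoint of a $\lambda$-walk from $u$ has distribution
$R(u,\cdot)$, where
\[
R=R_\lambda=\lambda\sum_{s\ge0}(1-\lambda)^sP^s .
\]
This is the personalized PageRank of $u$. For any vector $b$, the vector $y=Rb$ satisfies
\begin{equation}\label{eq:resolvent}
y=\lambda b+(1-\lambda)Py,\qquad\text{equivalently}\qquad
(I-P)y=\frac{\lambda}{1-\lambda}(b-y).
\end{equation}

\subsection{Relevant Probabilistic Bounds}

We measure entropy $H$, mutual information $I$, and relative entropy $\KL$ in nats.
The \emph{distance} between two distributions is their total variation distance.
Besides Chernoff bounds, we use Pinsker's inequality, which bounds the distance
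by $\sqrt{\KL/2}$, and two standard facts.

\begin{lemma}\label{lem:continuity}
Let $(X,Z)$ and $(X',Z')$ take values in $V\times V$, with $X$ and $X'$ identically
distributed. If the two pairs are at distance $\sigma$, then
$|I(X;Z)-I(X';Z')|\le7L\sqrt\sigma$.
\end{lemma}
\begin{proof}
Apply Fano's inequality to an optimal coupling, and bound the binary entropy of
$x$ by $2\sqrt x$. This gives $|H(Z)-H(Z')|\le\sigma\ln n+2\sqrt\sigma$ and
$|H(X,Z)-H(X',Z')|\le2\sigma\ln n+2\sqrt\sigma$. Now use $I(X;Z)=H(X)+H(Z)-H(X,Z)$.
\end{proof}

\emph{Clocks} are independent exponential random variables $(E_z)_{z\in V}$ of mean
$1$. The \emph{winner} for a distribution $p$ on $V$ is the $z$ that minimizes
$E_z/p(z)$. Since $E_z/p(z)$ is exponential with rate $p(z)$, the winner has
distribution $p$.

\begin{lemma}\label{lem:race}
Let $p_0,\dots,p_t$ be distributions on $V$, and let $M_z=\max_sp_s(z)$ and
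$m_z=\min_sp_s(z)$. With common clocks, the probability that their winners are
not all equal is at most $\sum_z(M_z-m_z)$.
\end{lemma}
\begin{proof}
If $E_z/m_z<E_x/M_x$ for all $x\ne z$, then $z$ wins for every $p_s$. This event has
probability at least $m_z/\sum_xM_x$, and the events for different $z$ are
disjoint. So the winners differ with probability at most
$\sum_z(M_z-m_z)/\sum_xM_x$, and the denominator is at least $1$.
\end{proof}

\section{Overview of Our Techniques}

\paragraph{One clustering step.}
Draw clocks, label each vertex $u$ by the winner for $R(u,\cdot)$, and group the
vertices by label. This partition has two useful properties. Its expected
entropy is at least the mutual information between the two ends of a stationary
$\lambda$-walk. Also, a stationary walk that is shorter than $1/\lambda$ by a
polylogarithmic factor is unlikely to ever cross a cluster boundary.

\paragraph{Why few steps suffice.}
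Define the \emph{gap} of a partition as the information that the end of a
$\lambda$-walk carries about its start, beyond the identity of the cluster. It is at
most $\ln n$, and when it is small, most walks mix within their clusters.

Suppose the gap is $g$ at rate $\lambda$. Cluster $r$ times at a slower rate
$\lambda'=\lambda/\poly\log n$, each time deleting the edges that are cut. By the first
property, each step raises the entropy of the partition by the current gap at
rate $\lambda'$. By the second, $\lambda$-walks hardly notice these steps, so the entropy
can rise by only about $g$ in total. Hence, after a uniformly random number of
steps, the expected gap at rate $\lambda'$ is about $g/r$. Even for $r=2$, repeating
this $O(\log\log n)$ times makes the gap small. The algorithm never has to
estimate the gap.

\paragraph{Computing the labels.}
The winner for $u$ is the mode of the tilted distribution proportional to
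$R(u,z)b(z)$, where $b(z)\propto1/E_z$. An ordinary walk from $u$ may end there with
probability only $1/n$. We could steer the walks if we knew the vector $Rb$, but
estimating $Rb$ is the same rare-event problem. Here we bootstrap as
in~\cite{LMOS20}. We cap $b$ at $1,n^\delta,n^{2\delta},\dots$ in turn. Walks steered for
one cap are reweighted to estimate the vector for the next cap, at the price of
a factor $n^\delta$ in the number of samples.

\paragraph{From mixing to expansion.}
Independent clustering steps also identify a \emph{core} of vertices whose walks
mix. We keep the vertices whose walks end in the core with probability at least
about $1/2$. Equation~\eqref{eq:resolvent} shows that this level set is already an
expander, so trimming does not cascade.

\section{Sampling Tilted Walks}\label{sec:tilted}

Fix the parameter $\delta$ of Theorem~\ref{thm:main}. For a positive vector $b$, define
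\[
\nu_u(z)=\frac{R(u,z)\,b(z)}{(Rb)(u)} .
\]

\begin{lemma}\label{lem:tilted}
Let $\lambda\in[1/n,1/2]$, $\alpha\in[n^{-10},1/2]$, $N\le\poly(n)$, and $b:V\to[1,n^6]$.
There is an algorithm with the following guarantees.
\begin{enumerate}[(i)]
\item With probability at least $1-n^{-10}$, it estimates every entry of $Rb$
within a factor $e^{\pm\alpha}$.
\item For every $u$, it outputs $N$ vertices reachable from $u$. Given a successful
outcome of the estimation, they are independent samples from a distribution
within distance $\alpha$ of $\nu_u$.
\item It takes $O(\delta^{-1}\log(L/\lambda))$ rounds and
$O(m)+n(n^\delta+N)\poly(L/(\lambda\alpha))$ total space.
\end{enumerate}
\end{lemma}

Samples belonging to different vertices $u$ need not be independent.

Given positive vectors $c$ and $\tilde y$, let $Z=\lambda c+(1-\lambda)P\tilde y$. The
\emph{$(c,\tilde y)$-steered walk}, when at $v$, stops with probability $\lambda c(v)/Z(v)$,
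and moves to $x$ with probability $(1-\lambda)P(v,x)\tilde y(x)/Z(v)$. We set
\[
K=n^\delta,\qquad J=\lceil6/\delta\rceil,\qquad l=\lceil30L/\lambda\rceil,\qquad
\beta=\frac{\alpha}{4l},\qquad b_j=\min\{b,K^j\}.
\]
Thus $b_0=\one$, $b_J=b$, and $b_j\le b_{j+1}\le Kb_j$ entrywise.

\begin{algorithm}[H]
\caption{Estimating $Rb$ and sampling from $\nu_u$.}\label{alg:tilted}
\begin{algorithmic}[1]
\State $\tilde y_0\gets\one$.
\For{$j\gets0,\dots,J-1$}
\State From each $u$, run $D=\Theta(KL/\beta^2)$ independent $(b_j,\tilde y_j)$-steered walks.
\State Give a walk $x_0,\dots,x_s$ that stops after $s<l$ steps the weight
\[
Y=Z(x_0)\cdot\frac{b_{j+1}(x_s)}{b_j(x_s)}\cdot\prod_{i=1}^s\frac{Z(x_i)}{\tilde y_j(x_i)} .
\]
\State Give every other walk the weight $Y=0$.
\State Let $\tilde y_{j+1}(u)$ be the average weight of the walks from $u$, or $1$ if that is larger.
\EndFor
\State From each $u$, run $N$ independent $(b,\tilde y_J)$-steered walks.
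\State Return $\tilde y_J$ and their endpoints, using $u$ for walks that take $l$ or more steps.
\end{algorithmic}
\end{algorithm}

\begin{proof}[Proof of Lemma~\ref{lem:tilted}]
Let $y_j=Rb_j$, so that $\one=y_0\le y_1\le\dots\le y_J$.

\paragraph{Success probability.}
We show by induction that $\tilde y_j=e^{\pm\beta}y_j$ entrywise. This holds for $j=0$.
Assume it for $j$. By~\eqref{eq:resolvent}, also $Z=e^{\pm\beta}y_j$.

Let $\omega=(x_0,\dots,x_s)$ be a walk with $x_0=u$ and $s<l$. Let $p(\omega)$ and $q(\omega)$ be
the probabilities that the $\lambda$-walk and the steered walk, respectively, follow
$\omega$ and then stop. Multiplying the transition probabilities gives
\begin{equation}\label{eq:steered}
q(\omega)=p(\omega)\,\frac{b_j(x_s)}{Z(u)}\prod_{i=1}^s\frac{\tilde y_j(x_i)}{Z(x_i)}
=e^{\pm2\beta l}\,\frac{p(\omega)\,b_j(x_s)}{y_j(u)} .
\end{equation}
Hence $Y(\omega)=p(\omega)b_{j+1}(x_s)/q(\omega)$. Since $e^{2\beta l}\le2$, we get
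$0\le Y\le2Ky_{j+1}(u)$.

Moreover, $\E Y$ equals $y_{j+1}(u)$ minus the contribution of walks with at least
$l$ steps. That contribution is at most $e^{-\lambda l}n^6\le\beta/4$, so
\[
(1-\beta/4)\,y_{j+1}(u)\le\E Y\le y_{j+1}(u).
\]
By a Chernoff bound, the average of $D$ weights is $(1\pm\beta/4)\E Y$ except with
probability $n^{-12}$. Raising it to $1$ can only reduce the error. A union bound
over $u$ and $j$ completes the induction and proves (i).

\paragraph{The samples.}
The distribution $\nu_u$ is that of the endpoint of a walk $\omega$ drawn with
probability $p(\omega)b(x_s)/y_J(u)$. Under this law, walks with at least $l$ steps
have total probability at most $\beta/4$. By~\eqref{eq:steered} with $j=J$, the steered
walk produces every other walk with at least $e^{-2\beta l}$ times the right
probability. The distance is therefore at most $2\beta l+\beta/4\le\alpha$.

\paragraph{Round complexity and space requirement.}
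The vector $Z$ and the steered transition probabilities are computed in $O(1)$
rounds. For each repetition, vertex $v$, and time $i<l$, we draw one independent
transition out of $v$, possibly ``stop''. To do so, we sort uniform random numbers
together with the prefix sums of the transition probabilities of $v$.

A walk that is at $v$ at time $i$ uses the transition drawn for $(v,i)$. No walk
uses a transition twice, so each walk has the correct law, and different
repetitions are independent.

As in~\cite{BCX11}, we compose transitions by doubling. For each dyadic interval
of times and each starting vertex, we store the final vertex, whether the walk
has stopped, and the product of the factors $Z/\tilde y_j$. The records for one
interval length are obtained from those for the previous length by one batch of
lookups. Thus each of the $J+1$ sampling stages takes $O(\log l)$ rounds and
$O(m+nl(D+N))$ space.
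\end{proof}

\section{Clustering by Correlated Sampling}\label{sec:clustering}

\subsection{Computing the Winners}

Given clocks, let $f(u)$ denote the winner for $R_\lambda(u,\cdot)$.

\begin{lemma}\label{lem:labels}
Let $\lambda\in[1/n,1/2]$ and $\eta\in[n^{-2},1/2]$. There is an algorithm
$\textsc{Labels}(G,\lambda,\eta)$ that draws clocks and assigns to every $u$ a vertex
$\tilde f(u)$ reachable from $u$, such that $\PP[\tilde f(u)\ne f(u)]\le\eta$ for each $u$.
It takes $O(\delta^{-1}\log(L/\lambda))$ rounds and
$O(m)+n^{1+\delta}\poly(L/(\lambda\eta))$ total space.
\end{lemma}
\begin{proof}
Let $\mathcal G$ be the event that all clocks lie in $[n^{-5},n]$. It fails with
probability at most $2n^{-4}$, in which case we set $\tilde f(u)=u$. Otherwise, let
$\xi=\eta/10$ and apply Lemma~\ref{lem:tilted} with
\[
b(z)=n/E_z,\qquad\alpha=\xi^4/(50L),\qquad N=\Theta(L/\alpha^2).
\]
Let $\tilde f(u)$ be the most frequent sample of $u$.

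Fix $u$ and put $T_z=E_z/R(u,z)$, so that $\nu_u(z)\propto1/T_z$. Let $T'\le T''$ be the two
smallest of these values, where possibly $T''=\infty$. The $T_z$ are independent
exponentials whose rates sum to $1$. So $T'$ is exponential with rate $1$, and given
$T'$ and the winner, $T''-T'$ is exponential with rate at most $1$. Except with
probability $2\xi$, we therefore have $T'\le1/\xi$ and $T''-T'\ge\xi$. These imply
$1/T'-1/T''\ge\xi^3/2$.

Next,
\[
\E\Bigl[\one_{\mathcal G}\sum_z1/T_z\Bigr]\le\int_{n^{-5}}^\infty\frac{e^{-x}}x\,dx\le5L ,
\]
so the probability that $\mathcal G$ holds and $\sum_z1/T_z>5L/\xi$ is at most $\xi$.

Outside these bad events, $\nu_u(f(u))$ exceeds every other entry of $\nu_u$ by at
least $\xi^4/(10L)=5\alpha$. By Lemma~\ref{lem:tilted} and a Chernoff bound, except with
probability $2n^{-10}$ all empirical frequencies are within $2\alpha$ of $\nu_u$, and
then $\tilde f(u)=f(u)$. The total failure probability is at most
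$3\xi+2n^{-4}+2n^{-10}\le\eta$.
\end{proof}

\subsection{Short Walks Keep Their Label}

A union bound over steps would only show that walks of length about
$1/\sqrt\lambda$ keep their label. We would then have to square the rate at each
change, which we cannot afford. The following lemma covers lengths close to $1/\lambda$.

\begin{lemma}\label{lem:short}
Let $t=2^j$ for an integer $j\ge0$. Let $\tilde f$ be the output of
$\textsc{Labels}(G,\lambda,\eta)$, and let $X_0,\dots,X_t$ be an independent stationary walk in
$G$. The probability that $\tilde f$ is not constant on the walk is at most
\[
(t+1)\eta+5(j+1)\sqrt{t\lambda L}.
\]
\end{lemma}
\begin{proof}
The first term accounts for the vertices of the walk with $\tilde f\ne f$. It remains
to analyze $f$. Let $h_z=R\one_z$, that is, $h_z(u)=R(u,z)$, and let $g_z=\sqrt{h_z}$. The
function $h_z$ is positive on the connected component of $z$ and zero elsewhere.
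Expressions involving $\ln h_z$ are restricted to that component.

We first consider one step. Combining the inequality
$(\sqrt a-\sqrt b)^2\le\frac14(a-b)(\ln a-\ln b)$ with~\eqref{eq:dirichlet}
and~\eqref{eq:resolvent} gives
\begin{align}
\sum_z\E\bigl(g_z(X_1)-g_z(X_0)\bigr)^2
&\le\frac{\lambda}{2(1-\lambda)}\sum_z\langle\one_z-h_z,\ln h_z\rangle\notag\\
&=\frac{\lambda}{2(1-\lambda)}\sum_u\pi(u)\bigl(\ln R(u,u)+H(R(u,\cdot))\bigr)
\le\lambda L.\label{eq:onestep}
\end{align}

The eigenvalues $x$ of $P$ lie in $[-1,1]$, where $1-x^s\le s(1-x)$. Hence,
by~\eqref{eq:dirichlet}, every function $g$ satisfies the Markov type
inequality~\cite{Bal92}
\[
\E\bigl(g(X_s)-g(X_0)\bigr)^2\le s\cdot\E\bigl(g(X_1)-g(X_0)\bigr)^2 .
\]
Let $\Delta_z=\max_{s\le t}|g_z(X_s)-g_z(X_0)|$. Each interval $[0,s]$ splits into at most
$j+1$ dyadic intervals. By Cauchy--Schwarz, $\Delta_z^2$ is at most $j+1$ times the sum of
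the squared increments of $g_z$ over all dyadic subintervals of $[0,t]$. Their
lengths add up to $(j+1)t$. So, by stationarity and~\eqref{eq:onestep},
\[
\sum_z\E\Delta_z^2\le\zeta:=(j+1)^2\,t\lambda L .
\]

Finally, fix the walk and apply Lemma~\ref{lem:race} to $p_s=R(X_s,\cdot)$. We have
$M_z\le(g_z(X_0)+\Delta_z)^2$ and $m_z\ge g_z(X_0)^2-2g_z(X_0)\Delta_z$. Therefore
$M_z-m_z\le4g_z(X_0)\Delta_z+\Delta_z^2$. Since $\sum_zg_z(X_0)^2=1$, Cauchy--Schwarz shows that
$f$ is nonconstant on the walk with probability at most
$\min\{1,4\sqrt\zeta+\zeta\}\le5\sqrt\zeta$.
\end{proof}

\subsection{Clustering Increases Entropy}

For a partition $\cC$, let $H(\cC)=-\sum_{C\in\cC}\pi(C)\ln\pi(C)$. Let $I(\cC,\lambda)$ be the mutual
information between the two ends of a stationary $\lambda$-walk in $G_\cC$. This walk
never leaves its cluster. So, with $R$ computed in $G_\cC$,
\begin{equation}\label{eq:gap}
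\gap(\cC,\lambda):=I(\cC,\lambda)-H(\cC)
=\sum_u\pi(u)\KL\bigl(R(u,\cdot)\,\|\,\pi_{C(u)}\bigr)\in[0,L].
\end{equation}
Define $\textsc{Refine}(\cC,\lambda,\eta)$ to run $\textsc{Labels}(G_\cC,\lambda,\eta)$ and group the vertices by
label. The result refines $\cC$, because $\tilde f(u)\in C(u)$.

\begin{lemma}\label{lem:entropy}
If $\cC'=\textsc{Refine}(\cC,\lambda,\eta)$, then $\E H(\cC')\ge H(\cC)+\gap(\cC,\lambda)-7L\sqrt\eta$.
\end{lemma}
\begin{proof}
Let $\rho$ be the randomness of the algorithm, let $X\sim\pi$ be independent of $\rho$, and
let $Z=\tilde f(X)$. Since $Z$ is determined by $X$ and $\rho$,
\[
\E H(\cC')=H(Z\mid\rho)=I(X;Z\mid\rho)=I(X;Z,\rho)\ge I(X;Z).
\]
The pair $(X,f(X))$ is distributed as the two ends of a stationary $\lambda$-walk in
$G_\cC$, and it is within distance $\eta$ of $(X,Z)$. Lemma~\ref{lem:continuity} gives
$I(X;Z)\ge I(\cC,\lambda)-7L\sqrt\eta$.
\end{proof}

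\section{Expander Decomposition}

\subsection{Closing the Gap}

Given $\eps$ and $k$ as in Theorem~\ref{thm:main}, set
\[
r=\lceil L^{1/k}\rceil,\qquad\lambda_j=\eps^2L^{-20j},\qquad\lambda_*=\lambda_{3k},\qquad\eta=\lambda_*^2 .
\]
Then $2\le r\le2L$ and $\lambda_*\ge1/n$, so Lemma~\ref{lem:labels} applies to every call below.

\begin{algorithm}[H]
\caption{$\textsc{MixingPartition}(G)$}\label{alg:mixing}
\begin{algorithmic}[1]
\State $\cC\gets\{V\}$.
\For{$j\gets1,\dots,3k$}
\State Draw $i$ uniformly from $\{0,\dots,r-1\}$.
\State Repeat $i$ times: $\cC\gets\textsc{Refine}(\cC,\lambda_j,\eta)$.
\EndFor
\State Return $\cC$.
\end{algorithmic}
\end{algorithm}

\begin{lemma}\label{lem:epoch}
If iteration $j$ of Algorithm~\ref{alg:mixing} starts with a partition $\cC_0$ and ends
with $\cC$, then
\[
\E\gap(\cC,\lambda_j)\le\frac{\gap(\cC_0,\lambda_{j-1})+L^{-2}}{r}+L^{-2}.
\]
\end{lemma}
\begin{proof}
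Write $\lambda=\lambda_{j-1}$. For the analysis, perform all $r$ refinements
$\cC_{i+1}=\textsc{Refine}(\cC_i,\lambda_j,\eta)$, for $0\le i<r$. The algorithm's partition $\cC$ is a
uniformly random one of $\cC_0,\dots,\cC_{r-1}$. Summing Lemma~\ref{lem:entropy} over $i$
and using $7L\sqrt\eta\le L^{-2}$, we get
\begin{equation}\label{eq:telescope}
\E\gap(\cC,\lambda_j)=\frac1r\sum_{i<r}\E\gap(\cC_i,\lambda_j)
\le\frac{\E H(\cC_r)-H(\cC_0)}r+L^{-2}.
\end{equation}

We bound $H(\cC_r)$ using walks at the \emph{previous} rate $\lambda$. Let $\mu_i$ be the law of
the two ends of a stationary $\lambda$-walk in $G_{\cC_i}$. The walks in $G_{\cC_i}$ and
$G_{\cC_{i+1}}$ can be coupled to agree until the former crosses a boundary of
$\cC_{i+1}$. Let $t$ be the least power of two with $t\ge(\ln n)/\lambda$. Then $t\le2L/\lambda$ and
$\log t+1\le2L$, and a $\lambda$-walk takes more than $t$ steps with probability at most
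$1/n$. Lemma~\ref{lem:short}, applied in $G_{\cC_i}$, bounds the expected distance
between $\mu_i$ and $\mu_{i+1}$ by
\[
\frac1n+(t+1)\eta+10L\sqrt{2L^2\lambda_j/\lambda}\le16L^{-8}.
\]
So the expected distance between $\mu_0$ and $\mu_r$ is at most $32L^{-7}$.
By~\eqref{eq:gap}, Lemma~\ref{lem:continuity}, and Jensen's inequality,
\[
\E H(\cC_r)\le\E I(\cC_r,\lambda)\le I(\cC_0,\lambda)+7L\sqrt{32L^{-7}}
\le H(\cC_0)+\gap(\cC_0,\lambda)+L^{-2}.
\]
Substituting this into~\eqref{eq:telescope} proves the lemma.
\end{proof}

\begin{lemma}\label{lem:mixing}
The output $\cC$ of Algorithm~\ref{alg:mixing} satisfies $\E\gap(\cC,\lambda_*)\le4L^{-2}$. The
expected weight of the edges between its clusters is at most $(\eps/40)\cdot\vol(V)/2$.
\end{lemma}
\begin{proof}
The initial gap is at most $L$. Since $r\ge2$, Lemma~\ref{lem:epoch} and induction
bound the expected gap after iteration $j$ by $Lr^{-j}+3L^{-2}$. Now use $r^{3k}\ge L^3$.

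A stationary step crosses a set of non-loop edges of weight $a$ with probability
$2a/\vol(V)$. By Lemma~\ref{lem:short} with $t=1$, for the edges newly cut by one
refinement this probability is at most $2\eta+5\sqrt{\lambda_1L}\le6\eps L^{-9}$. There are at
most $3kr\le L^2$ refinements.
\end{proof}

\subsection{From Mixing Clusters to Expanders}

In this subsection all walks are in $G_\cC$, and $\lambda\in[1/n,1/2]$. Let $d(u)$ be the
distance between $R(u,\cdot)$ and $\pi_{C(u)}$.

\begin{algorithm}[H]
\caption{$\textsc{Extract}(G,\cC,\lambda)$}\label{alg:extract}
\begin{algorithmic}[1]
\State Run $\Theta(L)$ independent copies of $\textsc{Labels}(G_\cC,\lambda,0.001)$ in parallel.
\State In each copy, use its clocks to find the winner $z_C$ for $\pi_C$, for every $C\in\cC$.
\State Let $A_0$ be the set of all $u$ with $\tilde f(u)=z_{C(u)}$ in at least $97\%$ of the copies.
\State Let $A$ be the union of those sets $A_0\cap C$ for which $\pi_C(A_0)\ge0.9$.
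\State Compute $\tilde y$, an estimate of $y=R\one_A$ with additive error $\lambda/100$.\label{line:y}
\State Draw $\theta$ uniformly from $[0.4,0.5]$, and let $W=\{u:\tilde y(u)\ge\theta\}$.
\State Return the nonempty sets $W\cap C$, for $C\in\cC$.
\end{algorithmic}
\end{algorithm}

Line~\ref{line:y} uses Lemma~\ref{lem:tilted} with $b=\one+\one_A$ and $\alpha=\lambda/400$, as $Rb=\one+y$.

\begin{lemma}\label{lem:extract}
With probability at least $1-n^{-9}$ over the choices made before $\theta$ is drawn,
the following hold.
\begin{enumerate}[(i)]
\item For every $\theta$, we have $\pi(V\setminus W)\le1000\sqrt{\gap(\cC,\lambda)}$.
\item For every $\theta$, each returned set is $(\lambda/20)$-expanding.
\item In expectation over $\theta$, the edges of $G_\cC$ that leave $W$ have weight at most
$11\sqrt\lambda\cdot\vol(V)/2$.
\end{enumerate}
\end{lemma}
\begin{proof}
In one copy, $f(u)$ and $z_{C(u)}$ form a coupling of $R(u,\cdot)$ and $\pi_{C(u)}$. So they
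differ with probability at least $d(u)$. By Lemma~\ref{lem:race}, they differ with
probability at most $2d(u)$. Replacing $f$ with $\tilde f$ changes this probability by
at most $0.001$.

By Chernoff bounds and Lemma~\ref{lem:tilted}, with probability $1-n^{-9}$ all
observed frequencies are within $0.005$ of their expectations and $\tilde y$ has the
stated accuracy. Assume this from now on. Then
\[
\{u:d(u)\le0.01\}\subseteq A_0\subseteq\{u:d(u)\le0.05\}.
\]
In particular, every $u\in A$ has $y(u)\ge0.9-0.05=0.85$, and so $A\subseteq W$.

\paragraph{Property (i).}
A cluster that does not contribute to $A$ has more than a tenth of its volume
outside $A_0$. Hence
$\pi(V\setminus A)\le10\,\pi(V\setminus A_0)\le1000\sum_u\pi(u)d(u)$.
The claim follows from~\eqref{eq:gap} and the inequalities of Pinsker and Jensen.

\paragraph{Property (ii).}
Let $U=W\cap C$ be a returned set. Then $A\cap C\ne\emptyset$, since otherwise $y$ vanishes on
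$C$. Take any cut of $U$. Let $a$ be its weight, and let $S$ be a side with
$\vol(S\cap A)\le\vol(C\cap A)/2$. We show that $\vol(S)\le20a/\lambda$.

We first bound $\vol(S\cap A)$. A $\lambda$-walk from $u\in S\cap A$ ends in $A\setminus S$ with
probability at least $\pi_C(A\setminus S)-d(u)\ge0.45-0.05=0.4$. Let $q$ be the probability
that it visits a vertex outside $W$. From the first such vertex $x$, it ends in $A$
with probability $y(x)\le0.51$. Therefore $0.85\le y(u)\le1-0.49q$, and $q\le0.31$.
The probability of leaving $W$ and still ending in $A$ is thus at most $0.51q\le0.16$.

It follows that, with probability at least $0.24$, the walk stays in $U$ and ends
outside $S$. In that case it takes an edge from $S$ to $U\setminus S$. Now start
$\lambda$-walks from the stationary measure that gives mass $\deg(v)$ to every vertex $v$.
The expected total number of steps from $S$ to $U\setminus S$ is $a\,\E\tau\le a/\lambda$. Hence
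\begin{equation}\label{eq:core}
\vol(S\cap A)\le\frac{a}{0.24\lambda}\le\frac{5a}\lambda .
\end{equation}

To bound all of $\vol(S)$, multiply~\eqref{eq:resolvent} by the degrees and sum over
$S$. Edges inside $S$ cancel, which leaves
\[
\frac\lambda{1-\lambda}\sum_{u\in S}\deg(u)\bigl(y(u)-\one_A(u)\bigr)
=\sum_{u\in S,\ v\in C\setminus S}w(u,v)\bigl(y(v)-y(u)\bigr).
\]
On the right, the terms with $v\in U$ contribute at most $a$. If $v\notin U$, then
$\tilde y(v)<\theta\le\tilde y(u)$, and so $y(v)-y(u)\le\lambda/50$. On the left, $y(u)\ge0.39$ for all
$u\in S$. Therefore
\[
0.39\vol(S)-\vol(S\cap A)\le a/\lambda+0.02\vol(S).
\]
Together with~\eqref{eq:core}, this gives $\vol(S)\le6a/(0.37\lambda)\le20a/\lambda$.

\paragraph{Property (iii).}
By~\eqref{eq:dirichlet} and~\eqref{eq:resolvent}, and since $y(\one_A-y)\le1/4$ entrywise,
\[
\E\bigl(y(X_1)-y(X_0)\bigr)^2=\frac{2\lambda}{1-\lambda}\langle\one_A-y,y\rangle\le\lambda .
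\]
The threshold separates $X_0$ from $X_1$ with probability at most
$10\,\E|\tilde y(X_1)-\tilde y(X_0)|\le10(\sqrt\lambda+\lambda/50)\le11\sqrt\lambda$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

\begin{algorithm}[H]
\caption{$\textsc{Decompose}(G)$}\label{alg:main}
\begin{algorithmic}[1]
\State $U\gets V$.
\For{$\Phi=\lceil2\log(8/\eps)/\log L\rceil$ phases, as long as $U\ne\emptyset$}
\State $\cC\gets\textsc{MixingPartition}(G\{U\})$.
\State Output the sets returned by $\textsc{Extract}(G\{U\},\cC,\lambda_*)$ and remove them from $U$.
\EndFor
\State Output the remaining vertices of $U$ as singletons.
\end{algorithmic}
\end{algorithm}

We run $\lceil L\rceil$ independent copies of Algorithm~\ref{alg:main} in parallel, and
return the partition that cuts the least weight. The parameters $n$ and $L$ always
refer to the input graph.

\paragraph{Conductance.}
Passing to $G\{U\}$ changes neither the degrees nor the edges between distinct
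vertices of $U$. There are $O(L^2)$ calls to \textsc{Extract} in total, and singletons
are trivially expanding. So by Lemma~\ref{lem:extract}(ii), with probability at
least $1-n^{-8}$, every set output by any copy is $\phi$-expanding in $G$ for
\[
\phi=\lambda_*/20=\eps^2L^{-60k}/20 .
\]

\paragraph{Success probability.}
Consider one copy, and let $U_i$ be the set $U$ after $i$ phases. By
Lemma~\ref{lem:mixing}, Lemma~\ref{lem:extract}(i), and Jensen's inequality,
\[
\E[\vol(U_{i+1})\mid U_i]\le(2000/L+n^{-9})\vol(U_i)\le L^{-1/2}\vol(U_i).
\]
Thus $\sum_i\E\vol(U_i)\le2\vol(V)$ and $\E\vol(U_\Phi)\le(\eps/8)\vol(V)$.

Suppose an edge inside $U_i$ leaves a set that is output in the next phase. Then it
either joins two clusters of $\cC$, or leaves $W$ within a cluster. By
Lemmas~\ref{lem:mixing} and~\ref{lem:extract}(iii), the expected weight of such edges,
given $U_i$, is at most
\[
\bigl(\eps/40+11\sqrt{\lambda_*}+n^{-9}\bigr)\vol(U_i)/2\le(\eps/20)\vol(U_i)/2 .
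\]
All other cut edges lie inside $U_\Phi$. Since $\vol(V)=2w(E)$, the expected cut weight
is at most $(\eps/10+\eps/8)\,w(E)\le\eps\,w(E)/4$. By Markov's inequality, all copies cut
more than $\eps\,w(E)$ with probability at most $4^{-L}=n^{-2}$. The overall failure
probability is below $1/n$.

\paragraph{Round complexity.}
A phase makes at most $3kr$ consecutive calls to \textsc{Labels}, then one parallel
batch of such calls, and then one call to Algorithm~\ref{alg:tilted}. Each of these takes
\[
O(\delta^{-1}\log(L/\lambda_*))=O\bigl(\delta^{-1}(k\log L+\log(1/\eps))\bigr)
\]
rounds. Building $G_\cC$, finding the $z_C$, and computing volumes and cut weights
take $O(1)$ rounds each. Multiplying by $O(kr)$ and by
$\Phi=O(1+\log(1/\eps)/\log L)$ gives the stated bound.

\paragraph{Space requirement.}
At most $O(L^2)$ calls run at the same time. Each uses
$O(m)+n^{1+\delta}\poly(L/\lambda_*)$ space, and $L/\lambda_*=(L^k/\eps)^{O(1)}$. This completes
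the proof. \qed

\subsection{Lower Bound}

The \textsc{1-vs.-2-Cycles} conjecture (see, e.g.,~\cite{RVW18,GKU19}) asserts that
$\Omega(\log n)$ rounds are needed to tell one cycle on $n$ vertices from two cycles on
$n/2$ vertices each. We use the form that allows strongly sublinear space per
machine and any polynomial total space.

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Suppose that a decomposition can be computed in $T\ge1$ rounds on graphs with at
most $n$ vertices. Start from the cycle instance with unit weights. Repeatedly
decompose the graph, contract the clusters, add up the weights of parallel
edges, delete the loops, and set aside the isolated vertices.

Since $\phi>0$, every cluster is connected, so each contraction preserves the number
of components. Each iteration multiplies the total weight, which is an integer,
by at most $\eps$. After $\lfloor\log n/\log(1/\eps)\rfloor+1$ iterations no edges remain, and
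we count the vertices that were set aside. This takes $O(T\log n/\log(1/\eps))$
rounds, so the conjecture implies $T=\Omega(\log(1/\eps))$.
\end{proof}

\section{PRAM Implementation}\label{sec:pram}

\begin{corollary}
For $\eps\ge1/\poly\log n$, an $(\eps,2^{-O(\log^2\log n)})$-expander decomposition can be
computed with probability $1-1/n$ on a PRAM, with depth $O(\log n\cdot\log^4\log n)$ and
work $\tO(m)+n^{1+o(1)}$.
\end{corollary}
\begin{proof}
The algorithm of Corollary~\ref{cor:main}(ii) is a sequence of $O(\log^4\log n)$ sorts,
prefix sums, and entrywise operations on records of $O(1)$ words. In particular,
it never stores a walk explicitly. Each of these operations has depth $O(\log n)$
and work nearly linear in the number of records~\cite{Col88,LF80}.
\end{proof}

\section{Application: Balanced Cuts}\label{sec:balanced}

Call a cut \emph{$c$-balanced} if both sides have volume at least $c\cdot\vol(V)$.

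\begin{corollary}
Let $\eps$ and $\phi=\eps^2/L^{O(k)}$ be as in Theorem~\ref{thm:main}. If $G$ has a
$1/3$-balanced cut of weight at most $\phi\,w(E)/10$, then a $1/4$-balanced cut of weight
at most $\eps\,w(E)$ can be found within the bounds of that theorem.
\end{corollary}
\begin{proof}
Let $S$ be a side of the promised cut, and let $U$ be a cluster of the
decomposition. Since $U$ is $\phi$-expanding, one of $U\cap S$ and $U\setminus S$ has volume at
most $w(E)/10=\vol(V)/20$. The other has volume at most $2\vol(V)/3$. Hence
$\vol(U)<3\vol(V)/4$.

If some cluster has volume at least $\vol(V)/4$, output it. Otherwise, order the
clusters arbitrarily and output the shortest prefix of volume at least
$\vol(V)/4$. Its volume is less than $\vol(V)/2$. In both cases, only edges between
clusters are cut.
\end{proof}

\end{document}
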